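\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=1in]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\let\theta=\vartheta
\let\rho=\varrho
\let\le=\leqslant
\let\ge=\geqslant
\newcommand{\HH}{\mathcal H}
\newcommand{\EE}{\mathbb E}
\newcommand{\step}[1]{\par\medskip\textit{#1}\par\nopagebreak\noindent\ignorespaces}

\begin{document}

\title{An Exact Clique Density Theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{extremal graph theory, clique density problem, Erd\H{o}s--Rademacher problem}
\subjclass[2020]{05C35}

\begin{abstract}
Reiher's clique density theorem gives an asymptotically optimal lower bound on the number
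of $r$-cliques in a graph with $n$ vertices and $e$ edges. Lov\'asz and Simonovits
conjectured in 1975 that, for large $n$, the exact minimum is attained by a complete
multipartite graph with a triangle-free graph inserted into one class.

Liu, Pikhurko, and Staden proved this for $r=3$ when the edge density is bounded away
from~$1$. We prove it in the same range for every~$r$. For $r\ge4$ we also determine all
extremal graphs, which confirms a conjecture of Liu and Pikhurko in this range.
\end{abstract}

\maketitle

\section{Introduction}

Let $T_m(n)$ be the balanced complete $m$-partite graph on $n$ vertices and let $t_m(n)$
be its number of edges. By Tur\'an's theorem~\cite{Tur}, more than $t_{r-1}(n)$ edges on
$n$ vertices force a clique of size~$r$. The Erd\H{o}s--Rademacher problem~\cite{Erd} asks
how many such cliques are forced. Write $k_r(G)$ for the number of $r$-cliques in $G$, and
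$g_r(n,e)$ for the minimum of $k_r(G)$ over all \emph{$(n,e)$-graphs}, that is, graphs with
$n$ vertices and $e$ edges.

Reiher's clique density theorem~\cite{Rei} solves this problem asymptotically. If $m$ is a
positive integer, $\theta\in[0,1]$, and $\lambda=n/(m+\theta)$, it states that
\begin{equation}\label{eq:cdt}
e=\Bigl(\tbinom m2+m\theta\Bigr)\lambda^2
\quad\text{implies}\quad
g_r(n,e)\ge\Bigl(\tbinom mr+\theta\tbinom m{r-1}\Bigr)\lambda^r\,.
\end{equation}
The bound is attained by a complete multipartite graph with $m$ classes of size $\lambda$
and one of size $\theta\lambda$, provided that these numbers are integers. Usually they are
not, and then the following construction is the candidate for the exact answer.

Given $1\le e\le\binom n2$, define $m$ by $t_m(n)<e\le t_{m+1}(n)$. Let $b$ be the least
positive integer for which
\[
q=t_m(n-b)+b(n-b)-e
\]
is nonnegative, and let $a_1\ge\dots\ge a_m$ be the class sizes of $T_m(n-b)$. Take the
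complete multipartite graph $K$ with classes $A_1,\dots,A_m,B$ of sizes $a_1,\dots,a_m,b$,
and delete $q$ edges between one vertex of $B$ and $A_m$. The resulting $(n,e)$-graph
$H(n,e)$ has
\[
h_r(n,e)=\sigma_r(a_1,\dots,a_m,b)-q\,\sigma_{r-2}(a_1,\dots,a_{m-1})
\]
cliques of size $r$, where $\sigma_j$ is the $j$th elementary symmetric polynomial and
$\sigma_0=1$. We also put $h_r(n,0)=0$.

Lov\'asz and Simonovits~\cite{LS76} conjectured that for large $n$ some extremal graph
arises from a complete multipartite graph by inserting a triangle-free graph into one
class. X.~Liu and Pikhurko~\cite{LP} showed that this is equivalent to the following
statement.

\begin{conj}\label{conj}
For every $r\ge3$, all sufficiently large $n$, and all $e\le\binom n2$ we have
$g_r(n,e)=h_r(n,e)$.
\end{conj}

For $r\ge4$ and $e>t_{r-1}(n)$, Liu and Pikhurko further conjectured that the extremal
graphs are precisely the members of the family $\HH(n,e)$ produced by the following two
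constructions.

\begin{enumerate}
\item[(I)] Choose $i\in[m]=\{1,\dots,m\}$, where $i=m$ is required if $q>0$. Replace the
subgraph of $K$ on $A_i\cup B$ by any triangle-free graph with $a_ib-q$ edges.
\item[(II)] Let $(x_1,\dots,x_m,x_0,q')=(a_1,\dots,a_m,b,q)$. If $q=0$ and $a_1\ge b+2$,
the choice $(a_2,\dots,a_m,a_1-1,b+1,a_1-b-1)$ is allowed as well. From the complete
multipartite graph with classes $V_0,\dots,V_m$ of sizes $x_0,\dots,x_m$ delete $q'$ edges,
each joining $V_0$ to a class of size $x_m$, so that no vertex of $V_0$ loses edges to two
different classes.
\end{enumerate}

We prove both conjectures whenever the edge density is bounded away from~$1$.

\begin{thm}\label{thm:main}
For every $r\ge3$ and $\varepsilon>0$ there is an $n_0$ such that
\[
g_r(n,e)=h_r(n,e)
\]
holds for all $n\ge n_0$ and $e\le\binom n2-\varepsilon n^2$. If, in addition, $r\ge4$ and
$e>t_{r-1}(n)$, then the $(n,e)$-graphs with exactly $g_r(n,e)$ cliques of size $r$ are
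precisely the members of $\HH(n,e)$.
\end{thm}

\begin{rem}
(1) Applying Theorem~\ref{thm:main} to large blow-ups of a given graph, one
recovers~\eqref{eq:cdt} for all $n$. This is not an independent proof of Reiher's theorem,
since we use a stability result which depends on it.

(2) We do not settle Conjecture~\ref{conj} for $e=\binom n2-o(n^2)$. That range seems to
require a different method: for $r=3$ it is shown in~\cite{LPS} that the unrestricted
conjecture for large $n$ implies the same statement for every $n$.
\end{rem}

Let us place the theorem among earlier results. The best convex lower bound on the clique
density is due to Bollob\'as~\cite{Bol}. Before Reiher's work, \eqref{eq:cdt} had been
proved by Razborov~\cite{Raz} for $r=3$ and by Nikiforov~\cite{Nik} for $r=4$. The almost
extremal graphs were described by Pikhurko and Razborov~\cite{PR} for $r=3$ and by Kim,
H.~Liu, Pikhurko, and Sharifzadeh~\cite{KLPS} for $r\ge4$. Recently Ma, Wang, and
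Zhu~\cite{MWZ} and Li, H.~Liu, and Zhang~\cite{LLZ} replaced the edge density
in~\eqref{eq:cdt} by the density of a larger clique, and Blekherman and Raymond~\cite{BR}
prescribed both. These extensions concern densities and do not sharpen~\eqref{eq:cdt} as a
bound on $g_r(n,e)$.

The closest predecessors of Theorem~\ref{thm:main} are two exact results. Lov\'asz and
Simonovits~\cite{LS83} proved their conjecture for $t_m(n)<e\le t_m(n)+\alpha n^2$, where
$\alpha=\alpha(r,m)$ is a very small constant. H.~Liu, Pikhurko, and Staden~\cite{LPS}
proved the case $r=3$ of Theorem~\ref{thm:main} and found the corresponding extremal graphs.
Thus the theorem is new for $r\ge4$.

Our proof quotes the main results of~\cite{LS83}, \cite{PR}, and~\cite{KLPS}. It does not
use the theorem of~\cite{LPS}, but it borrows from that paper the choice of a worst
counterexample and the resulting conditions on pairs of vertices. The bookkeeping with
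missing pairs and bad edges goes back to~\cite{LS83}. The main new ingredient is a pair of
rounding estimates for numerical ``configurations'', proved in Section~\ref{sec:round}.
They replace the long sequence of graph transformations carried out in~\cite{LPS}.

\section{Configurations}\label{sec:conf}

We begin with two facts about $H(n,e)$. The function $E(y)=t_m(n-y)+y(n-y)$ satisfies
$E(y)-E(y-1)=\lfloor (n-y)/m\rfloor-y+1$. So it increases strictly from $t_m(n)$ to
$t_{m+1}(n)$ as the integer $y$ runs from $0$ to $\lfloor n/(m+1)\rfloor$. Hence
$(a_1,\dots,a_m,b,q)$ is the unique integer solution of
\begin{equation}\label{eq:abq}
\begin{gathered}
a_m+1\ge a_1\ge\dots\ge a_m\ge b\ge1\,,\qquad 0\le q\le a_m-b\,,\\
a_1+\dots+a_m+b=n\,,\qquad \sigma_2(a_1,\dots,a_m,b)-q=e\,.
\end{gathered}
\end{equation}
If $q<a_m-b$, passing from $e$ to $e-1$ merely increases $q$ by one. If $q=a_m-b$, then
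$H(n,e-1)$ is complete multipartite with class sizes $a_1,\dots,a_{m-1},a_m+1,b-1$. In both
cases
\begin{equation}\label{eq:slope}
h_r(n,e)-h_r(n,e-1)=\sigma_{r-2}(a_1,\dots,a_{m-1})\,.
\end{equation}

For the rest of this section and the next, fix $r\ge3$, $m\ge r-1$, and $n,e$ with
$t_m(n)<e\le t_{m+1}(n)$, and write $h=h_r(n,e)$. The letter $P$ denotes a two-element
subset of $\{0,\dots,m\}$. For $x=(x_0,\dots,x_m)$ and distinct indices $i,j,k$ put
\[
w_P=\sigma_{r-2}(x_l\colon l\notin P)
\quad\text{and}\quad
s_{ijk}=\sigma_{r-3}\bigl(x_l\colon l\notin\{i,j,k\}\bigr)\,.
\]

A \emph{configuration} $(x,\mu)$ consists of nonnegative integers $x_0,\dots,x_m$ with sum
$n$ and nonnegative reals $\mu_P$ whose sum $|\mu|$ equals $\sigma_2(x)-e$. Its
\emph{value} is
\[
\Phi(x,\mu)=\sigma_r(x)-\sum_P\mu_Pw_P\,.
\]
One may think of a complete multipartite graph from which $\mu_P$ edges have been removed
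between the two classes indexed by $P$, but no such graph has to exist. Since
$\sigma_2(x)\ge e>t_m(n)$, all $x_i$ are in fact positive. As $m-2\ge r-3$, so are all
$s_{ijk}$. The identity
\begin{equation}\label{eq:w}
w_{ik}-w_{jk}=(x_j-x_i)s_{ijk}
\end{equation}
therefore shows that $w_P$ is maximal if and only if $P$ indexes two smallest entries
of~$x$.

A configuration is \emph{centred} if $\mu_P=0$ whenever $0\notin P$, and then we write
$\mu_i$ for $\mu_{0i}$. If $\mu_i\ge x_i-x_0+1$, we may \emph{shift towards $i$}, that is,
replace
\[
(x_0,\;x_i,\;\mu_i)\quad\text{by}\quad\bigl(x_0-1,\;x_i+1,\;\mu_i-(x_i-x_0+1)\bigr)\,.
\]
This preserves $x_0+x_i$ and $x_0x_i-\mu_i$. Thus it gives another centred configuration
and leaves $\sigma_r(x)-\mu_iw_{0i}$ unchanged, while each $w_{0j}$ with $j\ne i$ grows by
$s_{0ij}$. Consequently
\begin{equation}\label{eq:shift}
\text{a shift towards $i$ lowers the value by exactly }
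\sum_{j\in[m]\setminus\{i\}}\mu_js_{0ij}\,.
\end{equation}

The three lemmas of this section are variants of results in~\cite{LP} and~\cite{LPS}. We
prove them in the form needed later.

\begin{lem}\label{lem:min}
The least value of a configuration is $h$. If a configuration of value $h$ satisfies
\begin{equation}\label{eq:sorted}
x_1\ge\dots\ge x_m\ge x_0\quad\text{and}\quad|\mu|\le x_m-x_0\,,
\end{equation}
then $(x_1,\dots,x_m,x_0,|\mu|)=(a_1,\dots,a_m,b,q)$.
\end{lem}

\begin{proof}
The least value exists by compactness. Consider a configuration which attains it and
satisfies~\eqref{eq:sorted}. By~\eqref{eq:w} we may assume $\mu_{0m}=|\mu|$. Suppose that
$d=x_1-x_m-1$ is positive. Replacing $(x_1,x_m,\mu_{0m})$ by $(x_1-1,x_m+1,\mu_{0m}+d)$
gives a configuration, and the value changes by
\[
dw_{1m}-(|\mu|+d)(w_{0m}-s_{01m})+|\mu|w_{0m}=\bigl(|\mu|-d(x_1-x_0-1)\bigr)s_{01m}\,.
\]
This is negative because $x_1-x_0-1>x_m-x_0\ge|\mu|$, a contradiction. So $x_1\le x_m+1$.
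Now~\eqref{eq:abq} yields $(x_1,\dots,x_m,x_0,|\mu|)=(a_1,\dots,a_m,b,q)$, and the value
is~$h$.

It remains to find one minimiser satisfying~\eqref{eq:sorted}. Choose a minimiser for which
$\min_ix_i$ is least, and arrange that $x_1\ge\dots\ge x_m\ge x_0$ and $\mu_{0m}=|\mu|$. If
the integer $|\mu|$ exceeded $x_m-x_0$, a shift towards $m$ would preserve the value and
lower $x_0$.
\end{proof}

The \emph{join} of several graphs is obtained from their disjoint union by adding all
edges between different ones among them.

\begin{lem}\label{lem:join}
Let the $(n,e)$-graph $G$ be the join of $m-1$ independent sets and a graph on a set $W$
with $f\le|W|^2/4$ edges. Then $k_r(G)\ge h$, and equality implies $G\in\HH(n,e)$.
\end{lem}

\begin{proof}
Let $x_1,\dots,x_{m-1}$ be the sizes of the independent sets, let $x_0\ge0$ be the least
integer with $x_0(|W|-x_0)\ge f$, and put $x_m=|W|-x_0$. Setting $\mu_{0m}=x_0x_m-f$ and
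all other $\mu_P=0$, we get a configuration with $|\mu|\le x_m-x_0$. Its value counts the
$r$-cliques of $G$ with at most two vertices in $W$. So $k_r(G)\ge h$.

Suppose that equality holds. Then the value is $h$, and $G[W]$ is triangle-free, since a
triangle would extend to a further $r$-clique. If $|\mu|>0$, then $x_0,x_m$ are two
smallest entries of $x$ by~\eqref{eq:w}, and Lemma~\ref{lem:min} shows that $G$ arises
from~(I). If $|\mu|=0$, that lemma shows that $q=0$ and that $x$ is a rearrangement of
$(b,a_1,\dots,a_m)$. For $x_0=b$ we again have~(I). Otherwise $x_m-x_0\le1$, so $G[W]$ is
complete bipartite by the equality case of Mantel's theorem, and $G\cong H(n,e)$.
\end{proof}

Now let $G$ be any graph whose vertices are partitioned into nonempty classes
$V_0,\dots,V_m$ of sizes $x_0,\dots,x_m$. An edge inside a class is \emph{bad}, and a
nonadjacent pair of vertices from different classes is \emph{missing}. Let $M_P$ be the
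number of missing pairs between the two classes indexed by $P$. A set is
\emph{transversal} if it meets every class at most once. If $j(R)$ denotes the number of
missing pairs in $R$, then the number of transversal $r$-cliques is
\begin{equation}\label{eq:trans}
\sigma_r(x)-\sum_PM_Pw_P+Z\,,\qquad\text{where }Z=\sum_R\max\{j(R)-1,0\}
\end{equation}
and $R$ runs over the transversal $r$-sets. A \emph{fork} is a transversal triple in which
a designated vertex is adjacent to neither of the other two. Since $m+1\ge r$, the presence
of a fork implies $Z>0$.

\begin{lem}\label{lem:part}
Every $(m+1)$-partite $(n,e)$-graph $G$ satisfies $k_r(G)\ge h$, and equality implies
$G\in\HH(n,e)$.
\end{lem}

\begin{proof}
Label the classes so that $x_1\ge\dots\ge x_m\ge x_0$, and put $\mu_P=M_P$.
By~\eqref{eq:trans} we have $k_r(G)=\Phi(x,\mu)+Z\ge h$. Suppose that equality holds, so
that $\Phi(x,\mu)=h$ and there are no forks. By Lemma~\ref{lem:join} we may assume that at
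least two of the $\mu_P$ are positive. All the corresponding pairs maximise $w_P$, whence
$x_{m-1}=x_m$.

Thus every way of splitting $|\mu|$ between $\{0,m-1\}$ and $\{0,m\}$ gives a centred
configuration of value $h$. If $|\mu|>x_m-x_0+1$, one of them could be improved
by~\eqref{eq:shift}. So $2\le|\mu|\le x_m-x_0+1$. In particular $x_0<x_m$, and every
missing pair joins $V_0$ to a class of size $x_m$.

If $|\mu|\le x_m-x_0$, Lemma~\ref{lem:min} gives the first alternative in~(II). Otherwise
put all of $|\mu|$ on $\{0,m\}$ and shift towards $m$. Lemma~\ref{lem:min} now shows that
$q=0$, that $b=x_0-1$, and that $(x_1,\dots,x_{m-1},x_m+1)$ is a rearrangement of
$(a_1,\dots,a_m)$. As $x_{m-1}=x_m$, we have $a_1=x_m+1$, which gives the second
alternative in~(II).
\end{proof}

The same counts show, conversely, that every member of $\HH(n,e)$ has exactly $h$ cliques
of size $r$. In~(II) one has $Z=0$, and the second alternative reduces to the first by the
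shift just used.

\section{Two rounding estimates}\label{sec:round}

A graph with bad edges may have fewer cliques than the value of the configuration we shall
attach to it. To make up for this, we show that the value exceeds $h$ substantially when
$\mu$ is large and spread over several pairs. The first proof starts by moving to a vertex
of a polytope, a standard device in rounding arguments (compare~\cite{AS}).

\begin{lem}\label{lem:token}
Let $(x,\mu)$ be a centred configuration, and let $J$ be a graph whose vertex set $X$ is
the disjoint union of independent sets $X_1,\dots,X_m$. Let $\Lambda,S>0$, and let
$c_u\in[0,\Lambda]$ for $u\in X$. Suppose that
\[
\mu_i\ge\sum_{u\in X_i}c_u\,,\qquad x_i-x_0+2|X|\le\Lambda\,,\qquad s_{0ij}\ge S
\]
hold for all distinct $i,j\in[m]$. Then
\[
\Phi(x,\mu)\ge h+S\sum_{uv\in E(J)}(c_u+c_v-\Lambda)\,.
\]
\end{lem}

\begin{proof}
We use induction on $|X|$. For $|X|\le1$ the claim follows from Lemma~\ref{lem:min}, so let
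$|X|\ge2$. Vary $(c_u)$ in $[0,\Lambda]^X$ with $\sum_uc_u$ fixed, and adjust $\mu$ so that
each difference $\mu_i-\sum_{u\in X_i}c_u$ stays fixed. The hypotheses are preserved, and
both sides of the desired inequality are affine in $(c_u)$. It therefore suffices to treat
the vertices of this polytope, where at most one $c_u$ lies strictly between $0$ and
$\Lambda$. So we may assume that $c_u\in\{0,\Lambda\}$ for some $i$ and some $u\in X_i$.

If $c_u=0$, the edges at $u$ contribute nonpositive terms, and the induction hypothesis for
$J-u$ suffices. If $c_u=\Lambda$, then $\mu_i\ge\Lambda\ge x_i-x_0+1$ and we may shift
towards~$i$. By~\eqref{eq:shift} the value drops by at least
\[
S\sum_{j\ne i}\mu_j\ge S\sum_{v\colon uv\in E(J)}c_v
=S\sum_{v\colon uv\in E(J)}(c_u+c_v-\Lambda)\,.
\]
The shift lowers $\mu_i$ by at most $c_u$, raises each $x_j-x_0$ by at most $2$, and lowers
none of the $s_{0jk}$. Hence the induction hypothesis applies to the new configuration and
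$J-u$, and the claim follows.
\end{proof}

The second estimate is meant for configurations whose entries are almost equal.

\begin{lem}\label{lem:many}
Given a configuration $(x,\mu)$, put $\Delta=\max_ix_i-\min_ix_i$, $S=\min s_{ijk}$, and
$\mu'=|\mu|-\max_P\mu_P$. If a positive integer $\ell$ satisfies
$\ell(\Delta+\ell)\le|\mu|/m$, then
\[
\Phi(x,\mu)\ge h+\tfrac12\ell S\mu'\,.
\]
\end{lem}

\begin{proof}
Assume that $x_0$ is a smallest entry. For every pair $\{i,j\}\subseteq[m]$ move half of
$\mu_{ij}$ to $\mu_{0i}$ and half to $\mu_{0j}$. By~\eqref{eq:w} this does not increase the
value. In the resulting centred configuration choose $i$ with $\mu_i\ge|\mu|/m$. Every pair
other than $\{0,i\}$ has given at most half of its weight to $\mu_i$, so
$\sum_{j\ne i}\mu_j\ge\mu'/2$. We can shift $\ell$ times towards $i$, since this lowers
$\mu_i$ by $\ell(x_i-x_0+\ell)\le|\mu|/m$ in total. Each shift lowers the value by at least
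$S\mu'/2$, and the final value is at least $h$.
\end{proof}

\section{Worst counterexamples}\label{sec:worst}

We need two results from the literature. The first is due to Lov\'asz and
Simonovits~\cite{LS83}. It is contained in the formulation of their theorem given
in~\cite[Section~1]{LPS}.

\begin{thm}\label{thm:LS}
For $r\ge3$ and $m\ge r-1$ there is an $\alpha>0$ such that the following holds for large
$n$ and $t_m(n)<e\le t_m(n)+\alpha n^2$. Some $(n,e)$-graph $G$ with $k_r(G)=g_r(n,e)$ is
$(m+1)$-partite or is the join of $m-1$ independent sets and a triangle-free graph. If
$r\ge4$, this is true of every such $G$.
\end{thm}

From now on we consider sequences of graphs $G$ whose order $n$ tends to infinity, and we
suppress the index. The second result is the stability theorem of~\cite{PR} (for $r=3$)
and~\cite{KLPS} (for $r\ge4$), stated for sequences whose edge density converges.

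\begin{thm}\label{thm:stab}
Fix $r\ge3$, $m\ge r-1$, and $\theta\in(0,1]$, and put $\lambda=n/(m+\theta)$. Suppose that
\begin{equation}\label{eq:dens}
e(G)=\Bigl(\tbinom m2+m\theta+o(1)\Bigr)\lambda^2
\end{equation}
and $k_r(G)\le\bigl(\binom mr+\theta\binom m{r-1}+o(1)\bigr)\lambda^r$. Then by changing
$o(n^2)$ adjacencies one can turn $G$ into the join $G^*$ of independent sets
$A_1,\dots,A_{m-1}$, each of size $(1+o(1))\lambda$, and a triangle-free graph with
$(\theta+o(1))\lambda^2$ edges on a set $U$ of size $(1+\theta+o(1))\lambda$.
\end{thm}

For $\theta=1$ this just says that $G$ is close to $T_{m+1}(n)$. Define the \emph{deficit}
of an $n$-vertex graph $G$ by
\[
D(G)=h_r\bigl(n,e(G)\bigr)-k_r(G)\,.
\]
The following statement will be proved in Section~\ref{sec:exact}.

\begin{prop}\label{prop}
Let $r,m,\theta,\lambda$ be as in Theorem~\ref{thm:stab}. Suppose that a sequence of
$(n,e)$-graphs $G$ satisfies \eqref{eq:dens}, $t_m(n)<e\le t_{m+1}(n)$, and $D(G)\ge0$.
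Suppose further that
\begin{equation}\label{eq:worst}
D(G')\le D(G)\quad\text{for all $n$-vertex graphs $G'$ with $|e(G')-e|\le n$}\,.
\end{equation}
Then $G\in\HH(n,e)$ for infinitely many members of the sequence.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:main} assuming Proposition~\ref{prop}]
It suffices to treat $e\le t_N(n)$ for an arbitrary fixed $N\ge r$. Choose a small
$\alpha>0$ which works in Theorem~\ref{thm:LS} for all $m\in[r-1,N]$.

Suppose that for infinitely many $n$ some graph with at most $t_N(n)+n$ edges has positive
deficit, and for each such $n$ let $G$ be one of largest deficit. Since $h_r(n,e)=0$ for
$e\le t_{r-1}(n)$, we have $t_m(n)<e(G)\le t_{m+1}(n)$ for some $m\in[r-1,N]$.
Theorem~\ref{thm:LS} and Lemmas~\ref{lem:join} and~\ref{lem:part} imply
$e(G)>t_m(n)+\alpha n^2$. In particular $e(G)\le t_N(n)$, so~\eqref{eq:worst} holds. Along a
subsequence $m$ is constant and~\eqref{eq:dens} holds for some $\theta\in(0,1]$. But members
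of $\HH(n,e)$ have deficit zero, so Proposition~\ref{prop} gives a contradiction. This
proves the first assertion.

Now let $r\ge4$, and suppose that for infinitely many $n$ there is an $(n,e)$-graph
$G\notin\HH(n,e)$ with $t_{r-1}(n)<e\le t_N(n)$ and $D(G)=0$. By what we have just proved,
\eqref{eq:worst} holds. Theorem~\ref{thm:LS} and the two lemmas again give
$e>t_m(n)+\alpha n^2$, and a subsequence contradicts Proposition~\ref{prop}.
\end{proof}

\section{Exact clique counts}\label{sec:exact}

Here is the plan for proving Proposition~\ref{prop}. Condition~\eqref{eq:worst} restricts
the neighbourhood of every vertex and the common neighbourhood of every pair. If the
triangle-free graph in Theorem~\ref{thm:stab} is far from complete bipartite, these
restrictions already force $G$ to be a join, and Lemma~\ref{lem:join} applies.

Otherwise $G$ is close to a complete $(m+1)$-partite graph. We choose a suitable partition
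and let every bad edge cancel one missing pair. This produces a configuration whose value
is a lower bound on $k_r(G)$, up to a loss for each bad edge. One part of the losses is
paid for by the term $Z$ in~\eqref{eq:trans}. The rest is paid for by
Lemma~\ref{lem:token} if $\theta<1$, and by Lemma~\ref{lem:many} if $\theta=1$.

\begin{proof}[Proof of Proposition~\ref{prop}]
We pass to subsequences freely and assume that $n$ is large. All asymptotic estimates are
uniform in the vertices involved. Put $h=h_r(n,e)$, so that $k_r(G)\le h$, and put
\[
T=\tbinom{m-1}{r-2}\,,\qquad\tau=T\lambda^{r-2}\,,\qquad
S_0=\tbinom{m-2}{r-3}\lambda^{r-3}\,.
\]
These numbers are positive because $m\ge r-1$.

\step{First Step: Changing a pair or a vertex.}
The function $y\mapsto\bigl(\binom m2+my\bigr)/(m+y)^2$ is strictly increasing on $[0,1]$.
Let $|e'-e|\le n$. As $\theta>0$, we have $e'>t_m(n)$. If $e'\le t_{m+1}(n)$, then the
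parameters of $H(n,e')$ satisfy $a_i=(1+o(1))\lambda$ and $b=(\theta+o(1))\lambda$. Taking
$e'=e$, we see that Theorem~\ref{thm:stab} applies, and we fix $G^*,A_1,\dots,A_{m-1},U$
accordingly. Moreover, \eqref{eq:slope} gives $h_r(n,e')-h_r(n,e'-1)=\tau+o(n^{r-2})$.

If $e'>t_{m+1}(n)$, then $\theta=1$, and the same difference is
$\bigl(\binom m{r-2}+o(1)\bigr)\lambda^{r-2}\ge\tau$. Altogether,
\[
h_r(n,e+j)\ge h+j\tau-|j|\cdot o(n^{r-2})\qquad\text{for }|j|\le n\,.
\]
By~\eqref{eq:worst}, every $(n,e+j)$-graph $G'$ with $|j|\le n$ therefore satisfies
\begin{equation}\label{eq:change}
k_r(G')-k_r(G)\ge j\tau-|j|\cdot o(n^{r-2})\,.
\end{equation}

Let $\kappa(u,v)$ be the number of $(r-2)$-cliques in $N(u)\cap N(v)$. Deleting or adding
the single edge $uv$ shows that
\begin{equation}\label{eq:pair}
\begin{aligned}
\kappa(u,v)&\le\tau+o(n^{r-2})&&\text{if }uv\in E(G)\,,\\
\kappa(u,v)&\ge\tau-o(n^{r-2})&&\text{if }uv\notin E(G)\,.
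\end{aligned}
\end{equation}
Next, replace the neighbourhood of a vertex $v$ by
$(A_1\cup\dots\cup A_{m-1})\setminus\{v\}$. Then \eqref{eq:change} yields
\begin{equation}\label{eq:vertex}
k_{r-1}\bigl(G[N(v)]\bigr)\le\tbinom{m-1}{r-1}\lambda^{r-1}
+\tau\bigl(|N(v)|-(m-1)\lambda\bigr)+o(n^{r-1})\,.
\end{equation}

Say that a sequence of vertex sets $Q$ has \emph{limit polynomial} $\sum_jp_jz^j$ if
$k_j(G[Q])/\lambda^j\to p_j$ for every $j\ge0$, where $k_0=1$. Limit polynomials may be
computed in $G^*$ instead of $G$. We shall use~\eqref{eq:vertex} in the following form,
which is suggested by Shearer's probabilistic reading of such polynomials~\cite{She}.

\smallskip
\noindent$(*)$\quad\emph{If, along a subsequence, $N(v)$ has limit polynomial
$\EE(1+z)^Y$ for a bounded random variable $Y$ with nonnegative integer values, then
$Y\in\{m-1,m\}$ almost surely.}
\smallskip

Indeed, \eqref{eq:vertex} gives $\EE\psi(Y)\le0$ for
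$\psi(k)=\binom k{r-1}-\binom{m-1}{r-1}-T(k-m+1)$. We have $\psi(m-1)=\psi(m)=0$. The
second difference $\psi(k+1)-2\psi(k)+\psi(k-1)=\binom{k-1}{r-3}$ is nonnegative for
$k\ge1$ and positive for $k\in\{m-1,m\}$. So $\psi$ is positive at all other nonnegative
integers, and $(*)$ follows.

\step{Second Step: The case that $U$ has no large sparse subset.}
In this step we suppose that for some fixed $\eta\in(0,1)$, along a subsequence, every
subset of $U$ of size at least $(1-\eta)\lambda$ spans at least $\eta\lambda^2$ edges of
$G^*$. Being triangle-free, $G^*[U]$ then has maximum degree below $(1-\eta)\lambda$. Hence
$2\theta\le(1-\eta)(1+\theta)$, and so $\theta<1$.

Consider any sequence of vertices $v$, and a subsequence along which
\[
|N(v)\cap A_i|/\lambda\to y_i\,,\qquad|N(v)\cap U|/\lambda\to p\,,\qquad
e\bigl(G^*[N(v)\cap U]\bigr)/\lambda^2\to f\,.
\]
Summing the degree bound over $N(v)\cap U$ and over $U\setminus N(v)$, we get
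$2f\le(1-\eta)p$ and $\theta-f\le(1-\eta)(1+\theta-p)$, that is,
\[
p-2f\ge\eta p\quad\text{and}\quad 1-p+f\ge\eta(1+\theta-p)\,.
\]
So there is a random variable $Y_0$ taking the values $0,1,2$ with probabilities $1-p+f$,
$p-2f$, and $f$. Let $Y_1,\dots,Y_{m-1}$ be Bernoulli variables with means
$y_1,\dots,y_{m-1}$, all $m$ variables being independent. The limit polynomial of $N(v)$ is
\[
(1+pz+fz^2)\prod_{i=1}^{m-1}(1+y_iz)=\EE(1+z)^{Y_0+\dots+Y_{m-1}}\,.
\]
If $p<1+\theta$, then $Y_0=0$ has positive probability, so $(*)$ forces all $y_i=1$ and
then $f=0$. If $p=1+\theta$, then $f=\theta$ and $Y_0$ takes both values $1$ and $2$. In
this case $(*)$ forces one $y_i$ to be $0$ and all others to be $1$.

As the sequence of vertices was arbitrary, $V(G)$ has a partition into sets
$V_1,\dots,V_{m-1},W$ with the following properties. For $v\in V_i$ the set $N(v)$ differs
from $V(G)\setminus A_i$ in $o(n)$ vertices. For $v\in W$ it contains all but $o(n)$
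vertices of each $A_i$, while $N(v)\cap U$ spans $o(n^2)$ edges and thus has size below
$(1-\eta)\lambda$. Since $G$ and $G^*$ differ in $o(n^2)$ pairs, the sets $V_i$ and $W$
differ from $A_i$ and $U$ in $o(n)$ vertices.

For $u,v\in V_i$ the common neighbourhood has limit polynomial
$(1+z)^{m-1}(1+\theta z)$, whose coefficient of $z^{r-2}$ exceeds $T$. By~\eqref{eq:pair},
$V_i$ is independent. For $u\in V_i$ and $v\notin V_i$, every subsequential limit
polynomial of the common neighbourhood has the form $(1+z)^{m-2}(1+pz)$ with
$p\le\max\{\theta,1-\eta\}<1$. Its coefficient of $z^{r-2}$ is
$T-(1-p)\binom{m-2}{r-3}<T$, so $uv$ is an edge by~\eqref{eq:pair}. Thus $G$ is the join of
the independent sets $V_1,\dots,V_{m-1}$ and $G[W]$. As $\theta<1$, we have
$e(G[W])=(\theta+o(1))\lambda^2<|W|^2/4$, and Lemma~\ref{lem:join} gives $G\in\HH(n,e)$.

\step{Third Step: A partition and a counting formula.}
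We may now assume that no such $\eta$ exists. Then some subset of $U$ of size at least
$(1-o(1))\lambda$ spans $o(n^2)$ edges of $G^*$, and we delete these edges from $G^*$. Let
$A_m$ be a largest independent set of $G^*[U]$ and put $A_0=U\setminus A_m$. All degrees in
$G^*[U]$ are at most $|A_m|$. Summing them over $A_0$ gives
\[
e(G^*[U])+e(G^*[A_0])\le|A_0||A_m|
=\theta\lambda^2-(|A_m|-\lambda)(|A_m|-\theta\lambda)+o(n^2)\,.
\]
Since $|A_m|\ge(1-o(1))\lambda$, it follows that $|A_m|=(1+o(1))\lambda$ and
$e(G^*[A_0])=o(n^2)$. Hence $G$ differs in $o(n^2)$ pairs from the complete multipartite
graph with classes $A_0,\dots,A_m$.

Let $(y_0,\dots,y_m)\in[0,\theta]\times[0,1]^m$ be a subsequential limit of the vectors
$(|N(v)\cap A_i|/\lambda)_{i}$. The corresponding limit polynomial is $\prod_i(1+y_iz)$. By
$(*)$, a sum of independent Bernoulli variables with means $y_0,\dots,y_m$ lies in
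$\{m-1,m\}$ almost surely. So some $m-1$ of the $y_i$ equal $1$, and one of the other two
equals $0$. We may therefore choose for every vertex $v$ a vector
$y(v)\in[0,\theta]\times[0,1]^m$ and a pair $P(v)$ such that
\[
|N(v)\cap A_i|=\bigl(y_i(v)+o(1)\bigr)\lambda\ \text{ for all }i\,,\qquad
y_i(v)=1\ \text{ for }i\notin P(v)\,,\qquad\min_{i\in P(v)}y_i(v)=0\,.
\]

We partition $V(G)$ into classes $V_0,\dots,V_m$ as follows.
\begin{itemize}
\item If $\theta=1$, put $v$ into a class $V_i$ with $y_i(v)=0$.
\item If $\theta<1$, fix $\delta\in(0,\theta/4)$ so small that
\begin{equation}\label{eq:delta}
\sigma_{r-2}(\delta,\delta,\theta,\underbrace{1,\dots,1}_{m-2})<T\,.
\end{equation}
This is possible, as for $\delta=0$ the left side is $T-(1-\theta)\binom{m-2}{r-3}$. Since
$y_0(v)<1$, we have $P(v)=\{0,i\}$ for some $i$. Put $v$ into $V_i$ if $y_i(v)\le\delta$,
and into $V_0$ otherwise.
\end{itemize}
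All but $o(n)$ vertices $v\in A_i$ satisfy $y_i(v)=o(1)$ and $y_j(v)=|A_j|/\lambda+o(1)$
for $j\ne i$, and these are put into $V_i$. So $V_i$ differs from $A_i$ in $o(n)$ vertices.
We use the notation of Section~\ref{sec:conf} with $x_i=|V_i|$. There are $o(n^2)$ missing
pairs.

The class of a vertex $v$ is one of the two classes indexed by $P(v)$. Let $\nu(v)$ be the
number of non-neighbours of $v$ in the other one. Let $\rho(v)$ be the number of its
non-neighbours in the remaining $m-1$ classes, and let $\beta(v)$ be the number of bad
edges at~$v$. We always have $\rho(v)=o(n)$. If $\theta=1$ or $v\in V_0$, then also
$\beta(v)=o(n)$.

For a bad edge $uv$ in $V_i$, let $\kappa^*(u,v)$ count the transversal $(r-2)$-cliques in
$(N(u)\cap N(v))\setminus V_i$. \emph{If $\theta=1$ or $i=0$}, we claim that
\begin{equation}\label{eq:kstar}
\kappa^*(u,v)\ge\tau+S_0\bigl(\lambda-\nu(u)-\nu(v)\bigr)-o(n^{r-2})\,.
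\end{equation}
Indeed, if $P(u)\ne P(v)$, the common neighbourhood meets the $m$ other classes in sets of
sizes $\lambda-\nu(u),\lambda-\nu(v),\lambda,\dots,\lambda$, up to errors $o(n)$. Counting
only the cliques which use at most one of the first two sets gives~\eqref{eq:kstar}. If
$P(u)=P(v)$, the sizes are $t,\lambda,\dots,\lambda$ with
$t\ge\max\{0,\lambda-\nu(u)-\nu(v)\}$, and
$\sigma_{r-2}(t,\lambda,\dots,\lambda)\ge\tau+S_0t$. This proves the claim. As
$\kappa^*\le\kappa$, comparison with~\eqref{eq:pair} shows for the same bad edges that
\begin{equation}\label{eq:nu}
\nu(u)+\nu(v)\ge(1-o(1))\lambda\,.
\end{equation}

In the remaining steps we assign every bad edge $uv$ to a pair $P$, and call
$L(uv)=w_P-\kappa^*(u,v)$ its \emph{loss}. Let $\mu_P$ be $M_P$ minus the number of bad
edges assigned to $P$. Then $\sum_P\mu_P=\sigma_2(x)-e$, so $(x,\mu)$ is a configuration
provided that all $\mu_P\ge0$. Each clique counted by $\kappa^*(u,v)$ forms, together with
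$u$ and $v$, an $r$-clique whose only bad edge is $uv$. Adding these $r$-cliques to those
counted in~\eqref{eq:trans}, we obtain
\begin{equation}\label{eq:count}
k_r(G)\ge\Phi(x,\mu)+Z-\sum_{uv\text{ bad}}L(uv)\,.
\end{equation}

Finally, there are at least $\sum_v\nu(v)\rho(v)$ forks. Each lies in $\Omega(n^{r-3})$
transversal $r$-sets, and each of these contributes at least $1$ to $Z$ and contains at
most $r^3$ forks. Thus $Z\ge\Omega(n^{r-3})\sum_v\nu(v)\rho(v)$. Consequently, if all
vertices $u$ of a set $X$ satisfy $\nu(u)=\Omega(n)$ and $\beta(u)=o(n)$, then
\begin{equation}\label{eq:Z}
n^{r-3}\sum_{u\in X}\beta(u)\rho(u)\le Z/2\,.
\end{equation}

\step{Fourth Step: The case $\theta<1$.}
If $u\in V_i$ and $v\in V_j$ for distinct $i,j\in[m]$, then $\kappa(u,v)/\lambda^{r-2}$ is
at most the left side of~\eqref{eq:delta} plus $o(1)$. By~\eqref{eq:pair}, $uv$ is an edge.
So \emph{every missing pair meets $V_0$}.

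Let $X$ be the set of endpoints of bad edges in $V_0$, and let $X_i$ consist of those
$u\in X$ with $P(u)=\{0,i\}$. The definition of $V_0$ gives the upper bound in
\[
(\delta-o(1))\lambda\le\nu(u)\le(1-\delta+o(1))\lambda\qquad(u\in X)\,,
\]
and the lower bound then follows from~\eqref{eq:nu}. In particular $|X|=o(n)$,
and~\eqref{eq:Z} applies. Put $\Lambda=(1-\delta/2)\lambda$ and $c_u=\nu(u)-\beta(u)$, so
that $0<c_u\le\Lambda$ for $u\in X$.

The ends of a bad edge in $V_i$, where $i\in[m]$, are adjacent to all vertices outside
$V_0\cup V_i$. By~\eqref{eq:pair} they have only $o(n)$ common neighbours in $V_0$. So one
of them belongs to
\[
C_i=\{v\in V_i\colon\nu(v)\ge\theta\lambda/3\}\,.
\]
Every $v\in C_i$ has at least $\theta\lambda/3-|X|$ non-neighbours in $V_0\setminus X$,
whereas $\beta(v)\le(\delta+o(1))\lambda<\theta\lambda/4$.

For $i\in[m]$ assign the bad edges in $V_i$ to $\{0,i\}$. Assign each bad edge in $V_0$ to
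$P(u)$ for one of its ends $u$. Counting separately the missing pairs between $X_i$ and
$V_i$ and those between $V_0\setminus X$ and $C_i$, we get
\begin{equation}\label{eq:mu}
\mu_i\ge\sum_{u\in X_i}c_u+|C_i|\,.
\end{equation}
So $(x,\mu)$ is a centred configuration. Moreover, $\mu_i=0$ implies
$X_i=C_i=\varnothing$ and hence $M_{0i}=0$.

Put $S=\min s_{0ij}=(1+o(1))S_0$. There are three kinds of bad edges $uv$.
\begin{enumerate}
\item[(a)] If $u,v\in V_i$ with $i\in[m]$, then every transversal $(r-2)$-set avoiding
$V_0\cup V_i$ is counted by $\kappa^*(u,v)$, so $L(uv)\le0$. The inequality is strict if
$u$ and $v$ have a common neighbour in $V_0$, for that vertex has neighbours in all other
classes.
\item[(b)] If $u,v\in X_i$, then such a set is counted unless it contains a non-neighbour
of $u$ or~$v$. So $L(uv)\le(\rho(u)+\rho(v))n^{r-3}$. By~\eqref{eq:Z} these losses sum to
at most $Z/2$.
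\item[(c)] If $u\in X_i$ and $v\in X_j$ with $i\ne j$, we use~\eqref{eq:kstar}. As
$w_{0i}$ and $w_{0j}$ are $\tau+o(n^{r-2})$, and $\lambda-\Lambda=\delta\lambda/2$, it
gives
\[
L(uv)\le S_0\bigl(\nu(u)+\nu(v)-\lambda\bigr)+o(n^{r-2})<S(c_u+c_v-\Lambda)\,.
\]
\end{enumerate}

Let $J$ be the graph on $X$ formed by the edges of kind~(c). Since
$x_i-x_0+2|X|=(1-\theta+o(1))\lambda\le\Lambda$, and in view of~\eqref{eq:mu},
Lemma~\ref{lem:token} applies. Together with~\eqref{eq:count} it yields
\[
h\ge k_r(G)\ge\Phi(x,\mu)+\frac Z2-S\sum_{uv\in E(J)}(c_u+c_v-\Lambda)\ge h+\frac Z2\,.
\]
So equality holds throughout and $Z=0$. It follows that there are no forks, that $J$ has no
edges, that $\Phi(x,\mu)=h$, and that the ends of an edge of kind~(a) have no common
neighbour in $V_0$.

If there are no bad edges, Lemma~\ref{lem:part} gives $G\in\HH(n,e)$. Otherwise let $uv$ be
a bad edge, assigned to $\{0,i\}$, say. We show that $\mu_j=0$ for all
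$j\in[m]\setminus\{i\}$. If $uv$ is of kind~(a), every vertex of $V_0$ has a non-neighbour
in $V_i$. As there are no forks, $M_{0j}=0$ and hence $\mu_j=0$. If $uv$ is of kind~(b),
then~\eqref{eq:mu} and~\eqref{eq:nu} give
\[
\mu_i\ge c_u+c_v\ge(1-o(1))\lambda\ge x_i-x_0+1\,.
\]
So we can shift towards $i$. The value cannot drop below $h$, and~\eqref{eq:shift} gives
$\mu_j=0$.

By the observation following~\eqref{eq:mu}, $G$ is now the join of the independent sets
$V_j$, $j\in[m]\setminus\{i\}$, and a graph on $V_0\cup V_i$ with $x_0x_i-\mu_i$ edges.
Lemma~\ref{lem:join} gives $G\in\HH(n,e)$.

\step{Fifth Step: The case $\theta=1$.}
This time let $X=\{u\in V(G)\colon\nu(u)\ge\lambda/3\}$ and $X_P=\{u\in X\colon P(u)=P\}$.
By~\eqref{eq:nu} every bad edge has an end $u\in X$. Choose one such end, call it the
\emph{owner} of the edge, and assign the edge to $P(u)$. If $X=\varnothing$, then
Lemma~\ref{lem:part} finishes the proof, so assume $X\ne\varnothing$.

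We have $M_P\ge|X_P|\lambda/6$, while at most $|X_P|\cdot o(n)$ bad edges are assigned to
$P$. Hence
\begin{equation}\label{eq:muP}
\mu_P\ge M_P/2\ge|X_P|\lambda/12\,.
\end{equation}
Thus $(x,\mu)$ is a configuration with $\lambda/12\le|\mu|=o(n^2)$.

Fix $u\in X_P$, and let $M$ be the total number of missing pairs. If $u$ owns $uv$, then a
transversal $(r-2)$-set avoiding the two classes indexed by $P$ is counted by
$\kappa^*(u,v)$ unless it contains a non-neighbour of $u$, a non-neighbour of $v$, or a
missing pair. Summed over all edges $uv$ owned by $u$, the numbers of these three kinds of
exceptional sets are at most
\[
\beta(u)\rho(u)n^{r-3}\,,\qquad(M-M_P)n^{r-3}\,,\qquad\text{and}\qquad
\beta(u)(M-M_P)n^{r-4}\,.
\]
For the second bound, note that $v$ and its non-neighbour form a missing pair which is not
counted by $M_P$, and that this pair determines $v$.

Now sum over $u\in X$, and use~\eqref{eq:Z}, \eqref{eq:muP}, and $n=(m+1)\lambda$. With
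$\mu'=|\mu|-\max_P\mu_P$ we obtain
\begin{align*}
\sum_{uv\text{ bad}}L(uv)&\le\frac Z2+2n^{r-3}\sum_P|X_P|(M-M_P)\\
&\le\frac Z2+48(m+1)n^{r-4}\sum_P\mu_P(|\mu|-\mu_P)
\le\frac Z2+96(m+1)n^{r-4}|\mu|\mu'\,.
\end{align*}
The last inequality holds because the term with the largest $\mu_P$ is at most
$|\mu|\mu'$, and so is the sum of all other terms.

In the notation of Lemma~\ref{lem:many} we have $\Delta=o(n)$ and $S=(1+o(1))S_0$. Fix a
constant $C$ with $CS\ge200(m+1)n^{r-3}$, and put $\ell=\lceil C|\mu|/n\rceil$. The bounds
on $|\mu|$ give $\ell=O(|\mu|/n)$ and $\ell=o(n)$. Therefore $\ell(\Delta+\ell)=o(|\mu|)$,
and Lemma~\ref{lem:many} yields $\Phi(x,\mu)\ge h+100(m+1)n^{r-4}|\mu|\mu'$. Substituting
into~\eqref{eq:count}, we find
\[
h\ge k_r(G)\ge h+4(m+1)n^{r-4}|\mu|\mu'\,.
\]
So $\mu'=0$, that is, only one pair $P=\{i,j\}$ has $\mu_P>0$. By~\eqref{eq:muP}, all
missing pairs lie between $V_i$ and $V_j$, and $X=X_P$. Hence all bad edges lie in $V_i$ or
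in $V_j$. Thus $G$ is the join of $m-1$ independent sets and a graph on $V_i\cup V_j$ with
$x_ix_j-\mu_P$ edges, and Lemma~\ref{lem:join} gives $G\in\HH(n,e)$. This completes the
proof of Proposition~\ref{prop} and of Theorem~\ref{thm:main}.
\end{proof}

\end{document}
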